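# Stable non-round Einstein metrics on the five-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all non-positive eigenvalues of the Einstein operator of a simply connected Sasaki–Einstein 5-manifold from the deformation theory of its cone. It follows that $S^5$ carries non-round Einstein metrics, including a ten-parameter family, that are dynamically stable under Ricci flow. We also show that a 3-Sasakian manifold with generic fibre $SO(3)$ is stable if and only if $b_2=0$, and we find infinitely many strictly stable examples in dimension seven.

## 1. Introduction

Let $(M,g)$ be closed and connected, with $\mathrm{Ric}=\Lambda g$ and $\Lambda>0$. Let
$$P=\nabla^*\nabla-2\mathring R$$
act on transverse traceless (TT) symmetric 2-tensors. The metric is *stable* if $P\ge0$ and *strictly stable* if $P>0$. Its *coindex* is the number of negative eigenvalues of $P$. It is *dynamically stable* if the normalized Ricci flow from every nearby metric stays near $g$ and converges to an Einstein metric, modulo diffeomorphisms.

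### Previous results

Metrics with parallel spinors are stable [DWW]. For real Killing spinors, the known results point the other way. C. Wang and M. Wang proved instability for many homogeneous examples [WW1] and for strict nearly Kähler 6-manifolds with $b_2+b_3>0$ [WW2]. With Semmelmann, they proved that a Sasaki–Einstein manifold has coindex at least $b_2$ [SWW]. This left open what happens without such cohomology, and whether a strictly stable manifold with a real Killing spinor must have constant curvature.

More generally, few stable metrics with $\Lambda>0$ are known; see the survey [SS]. Up to coverings, they are certain symmetric spaces [Ko, CH], the space $E_7/PSO(8)$ [SSW], and further normal homogeneous spaces [Sc]. Results on non-round Einstein spheres, such as Böhm's, have been instability results [GHP, Bö].

### New results

Let $L(a)$ be the link of $z_0^{a_0}+\dots+z_3^{a_3}=0$. The four links below are diffeomorphic to $S^5$. They carry Sasaki–Einstein metrics constructed by Boyer, Galicki and Kollár [BGK].

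**Theorem A.**

1. *The metrics on $L(2,3,7,40)$, $L(2,3,7,41)$ and $L(2,3,11,13)$ are strictly stable.*
2. *The metric on $L(2,3,7,35)$ is stable. Near it, the moduli space of Einstein metrics on $S^5$ is a ten-dimensional orbifold consisting of Sasaki–Einstein metrics.*

*These four metrics are pairwise non-isometric and have one-dimensional isometry groups. They, and all sufficiently close members of the family in (2), are local maxima of Perelman's shrinker entropy and of the Yamabe functional, and they are dynamically stable.*

Thus a non-empty open set of metrics on $S^5$ flows to non-round Einstein metrics. To my knowledge, these are the first stable non-round Einstein metrics on a sphere, and the first stable positive Einstein metrics on a closed manifold that are not locally homogeneous.

Theorem A comes from a complete solution of the linear stability problem in dimension five. Normalize a Sasaki–Einstein 5-manifold by $\Lambda=4$. Let $C$ be its cone without the vertex, $\Theta$ the holomorphic tangent sheaf, and $\xi$ the Reeb field. The finite-dimensional space
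$$T^1=H^1(C,\Theta)$$
is the space of first-order deformations of the cone singularity. An element has *weight* $w$ if $\mathcal L_\xi$ acts on it by $iw$.

**Theorem B.** *Let $M$ be a simply connected Sasaki–Einstein 5-manifold. The non-positive eigenvalues of $P$, with multiplicity, are exactly the non-positive numbers among*
$$(w+2)^2-4,\qquad (w+3)^2-4,\qquad (w+4)^2-4,$$
*where $w$ runs over the weights of $T^1$ with multiplicity. The weights are symmetric about $-3$, and $-3$ has multiplicity $b_2(M)$.*

*In particular, $M$ is stable if and only if no weight lies in $(-6,0)$. It is strictly stable if and only if no weight lies in $[-6,0]$.*

The next two results are converses to the Betti number obstruction of [SWW].

**Corollary C.** *Let $M$ be as in Theorem B, with $b_2(M)=0$. For every large prime $\ell$, the subgroup $\mathbb Z_\ell$ of the Reeb circle acts freely and $M/\mathbb Z_\ell$ is stable. Infinitely many pairwise non-isometric Einstein metrics on $S^5$ have such quotients that are strictly and dynamically stable.*

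**Theorem D.** *Let $M^{4n+3}$ be 3-Sasakian, with $n\ge1$.*

1. *The only possible negative eigenvalues of $P$ are $-8n$, with multiplicity $3b_2(M)$, and $-(4n+1)$. The second does not occur if the generic Reeb orbit is $SO(3)$. In that case the coindex equals $3b_2(M)$.*
2. *The 3-Sasakian 7-manifolds $H_k$ over Hitchin's orbifolds, $k\ge2$, are strictly and dynamically stable. Their universal covers realize infinitely many homotopy types.*

The question of whether every non-round simply connected nearly Kähler 6-manifold is unstable is not settled here.

**Sources of ideas.** We study homogeneous harmonic tensors on the cone, as in [HS, FHN]. Van Coevering related weight-zero deformations to infinitesimal Einstein deformations [vC1]. In physics, Eager, Schmude and Tachikawa related short Kaluza–Klein multiplets to Kohn–Rossi cohomology [EST], which suggests that low eigenvalues should be cohomological. Lemma 2.1 is a form of the unitarity bound of superconformal quantum mechanics.

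We use the following results of Kröncke. Here $\lambda_1$ is the first positive eigenvalue of the Laplacian on functions.

**(K)** Suppose $g$ is stable, $\lambda_1>2\Lambda$, and every element of $\ker P$ is tangent to a curve of Einstein metrics. Then $g$ is a local maximum of the shrinker entropy ([Kr1, Theorem 1.3], with the second variation in [CH]). An Einstein metric that locally maximizes this entropy is dynamically stable [Kr1, Theorem 1.1] and locally maximizes the Yamabe functional [Kr2].

## 2. Harmonic tensors on the cone

Let $M^{2m-1}$ be Sasaki–Einstein, with $m\ge3$ and $\Lambda=2m-2$. The cone $C=(0,\infty)\times M$, with metric $dr^2+r^2g$, is Ricci-flat Kähler. Put $V=r\partial_r$, $\xi=JV$ and $\eta=g(\xi,\cdot)$. Then $\nabla V=\mathrm{Id}$, and the curvature tensor of $C$ vanishes when any argument is $V$. Tensors may be complex.

On $C$, let $\Delta$ be the Lichnerowicz Laplacian, and call a tensor *harmonic* if $\Delta$ annihilates it. This operator commutes with parallel bundle maps and with the divergence of 2-tensors. On forms it is the Hodge Laplacian. On 1-forms and on forms of type $(2,0)$ or $(0,2)$ it equals $\nabla^*\nabla$.

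A tensor $S$ has *rate* $\nu\in\mathbb C$ if $\nabla_VS=\nu S$. Separation of variables gives three standard facts.

**(C1)** If $S\neq0$ has rate $\nu$ and $\nabla^*\nabla S=0$, then $\nu(\nu+2m-2)\in[0,\infty)$. If moreover $\nu=0$, then $S$ is parallel. A parallel tensor with $S(V,\dots)=0$ is zero, since $\nabla V=\mathrm{Id}$.

**(C2)** For a $p$-form $a$ on $M$, the form $r^{\nu+p}a$ is coclosed if and only if $a$ is. In that case
$$\Delta(r^{\nu+p}a)=r^{\nu+p-2}\big(\Delta_M-(\nu+p)(\nu+2m-2-p)\big)a .$$

**(C3)** For a symmetric 2-tensor $h$ on $M$, the tensor $r^{\nu+2}h$ is TT if and only if $h$ is. In that case
$$\Delta(r^{\nu+2}h)=r^{\nu}\big(P-\nu(\nu+2m-2)\big)h .$$

The two properties of $V$ above give a fourth.

**(C4)** If $S$ is a harmonic 2-tensor, then $\Delta(S(V,\cdot))=-2\operatorname{div}S$, where $\operatorname{div}S=\sum_j(\nabla_{e_j}S)(e_j,\cdot)$.

Let $\bar Z=\frac12(V+i\xi)$. This field is antiholomorphic, so $\mathcal L_{\bar Z}=\bar\partial\iota_{\bar Z}+\iota_{\bar Z}\bar\partial$.

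**Lemma 2.1.** *Let $\beta\ne0$ be a harmonic $(p,l)$-form of real rate $\nu>1-m$, with $\nabla_\xi\beta=ic\beta$. Then $\nu\ge c-2l$. Equality holds if and only if $\bar\partial\beta=0$ and $(\bar\partial^*+\iota_{\bar Z})\beta=0$.*

*Proof.* The adjoint of $\bar\partial$ for the measure $e^{-r^2/2}\,d\mathrm{vol}$ is $\bar\partial^\dagger=\bar\partial^*+\iota_{\bar Z}$. Hence
$$\bar\partial\bar\partial^\dagger+\bar\partial^\dagger\bar\partial=\tfrac12\Delta+\mathcal L_{\bar Z}.$$
On $(p,l)$-forms, $\mathcal L_V=\nabla_V+p+l$ and $\mathcal L_\xi=\nabla_\xi+i(p-l)$. Integration by parts therefore gives
$$\|\bar\partial\beta\|^2+\|\bar\partial^\dagger\beta\|^2=\tfrac12(\nu-c+2l)\|\beta\|^2 .$$
The boundary terms at $r=\delta$ are $O(\delta^{2\nu+2m-2})$ and tend to zero. ∎

**Lemma 2.2.** *If the Reeb flow is periodic with period at most $\pi$, then $\lambda_1\ge4m>2\Lambda$.*

*Proof.* Take an eigenfunction $u$ with eigenvalue $\nu(\nu+2m-2)$, $\nu>0$. We may assume $\xi u=icu$ with $c\ge0$.

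If $c\ne0$, then $c\ge2$, and Lemma 2.1 applied to $r^\nu u$ gives $\nu\ge2$. If $c=0$, then $u$ descends to the Kähler–Einstein orbifold $M/S^1$, whose Einstein constant is $2m$. The Lichnerowicz–Matsushima estimate gives the bound $4m$ there. ∎

**Proposition 2.3.** *Let $h$ be TT with $Ph=\mu h$ and $\mu\le0$. Put*
$$\nu=1-m+\sqrt{(m-1)^2+\mu},$$
*so that $H=r^{\nu+2}h$ is harmonic. Then:*

(a) *Every harmonic 2-tensor of rate $\nu$ is divergence-free.*

(b) *$h(\xi,\cdot)=0$.*

*Proof.* Either $\nu\in[1-m,0]$, or $\nu=1-m+is$ with $s\neq0$ real.

(a) The divergence is a harmonic 1-form of rate $\nu-1$. The number $(\nu-1)(\nu+2m-3)$ is negative in the first case and non-real in the second. So the divergence vanishes by (C1).

(b) The form $\theta=h(\xi,\cdot)$ is coclosed, because $h$ is divergence-free and $\xi$ is Killing. By (a) and (C4), applied to $H(J\cdot,\cdot)$, the form $r^{\nu+2}\theta$ is harmonic. By (C2),
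$$\Delta_M\theta=(\nu+2)(\nu+2m-2)\theta=(2\Lambda+\mu+2\nu)\theta .$$
Bochner's formula gives $\Delta_M\ge2\Lambda$ on coclosed 1-forms, with equality exactly on Killing forms. If $\mu<0$, then $\mu+2\nu$ is negative or non-real, so $\theta=0$.

Suppose $\mu=0$. Then $\nu=0$, and we may take $h$ real. Regard $H$ as an endomorphism. The equality case says that $K=H\xi$ is a Killing field on $M$, and hence on $C$.

Write $H=H'+H''$, where $H'$ commutes and $H''$ anticommutes with $J$. The endomorphism $S=JH''$ is symmetric, and it is divergence-free by (a). Since $HV=0$,
$$K=JH'V-JH''V=-2SV .$$
As $K$ is Killing, the vector field $SK$ is divergence-free. Its flux through a level set of $r$ is both constant and proportional to $r^{2m}$, so it vanishes. Thus
$$0=\int_M\langle SK,V\rangle=-\tfrac12\int_M|K|^2,$$
and $\theta=0$. ∎

It follows that the parts of $H$ of types $(1,1)$, $(2,0)$ and $(0,2)$ are each harmonic, TT, and annihilated by $V$ and $\xi$. By (C3), the corresponding parts of $h$ are again TT eigentensors with eigenvalue $\mu$.

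## 3. The spectrum in dimension five

Let $m=3$ and let $M$ be simply connected. A tensor on $M$ is *horizontal* if $\xi$ annihilates it. Write $d\eta=2\omega_0$, and put $\vartheta=dr/r+i\eta$, a form of type $(1,0)$. The cone has a parallel holomorphic volume form
$$\Omega=r^3\vartheta\wedge\sigma,$$
where $\sigma$ is a horizontal $(2,0)$-form with $d\sigma=3i\eta\wedge\sigma$.

Let $\Lambda^-$ be the bundle of horizontal primitive $(1,1)$-forms. These are the anti-self-dual forms on $\ker\eta$. For $q\in\mathbb R$, set
$$A_q=\{a\in\Gamma(\Lambda^-\otimes\mathbb C):\ da=iq\,\eta\wedge a\}.$$
Equivalently, $a\in A_q$ if and only if $\eta\wedge da=0$ and $\mathcal L_\xi a=iqa$. Conjugation exchanges $A_q$ and $A_{-q}$.

**Proposition 3.1.** *For $\mu\le0$, the complexified $\mu$-eigenspace of $P$ is isomorphic to*
$$\bigoplus_{\epsilon\in\{-1,0,1\}}\ \bigoplus_{(q+\epsilon)^2=\mu+4}A_q .$$
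*On the tensors in the summand $(\epsilon,q)$, the operator $\mathcal L_\xi$ acts by $i(q+3\epsilon)$.*

*Proof.* By Section 2, it suffices to consider horizontal tensors of pure type. We may also diagonalize $\mathcal L_\xi$ on each eigenspace.

*Type $(1,1)$.* Put $a=h(J\cdot,\cdot)\in\Gamma(\Lambda^-\otimes\mathbb C)$. By (C2) and (C3), $h$ is TT with $Ph=\mu h$ if and only if $a$ is coclosed with $\Delta_Ma=(\mu+4)a$.

We have $*a=-\eta\wedge a$ and $d\eta\wedge a=0$. So $a$ is coclosed exactly when $\eta\wedge da=0$. For $a\in A_q$ we get $*da=-iqa$, and hence $\Delta_Ma=-(*d)^2a=q^2a$. This gives the summands with $\epsilon=0$.

*Type $(0,2)$.* The map
$$\Psi(H)=\sum_j\iota_{e_j}H\wedge\iota_{e_j}\Omega$$
is a parallel isomorphism from symmetric tensors of type $(0,2)$ to primitive $(2,1)$-forms. The Hodge star acts on such forms by a constant. Also, $\partial\Psi(H)$ is a non-zero multiple of $\operatorname{div}H\wedge\Omega$. Under $\Psi$, horizontal tensors $H=r^{\nu+2}h$ correspond to the forms
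$$\beta=r^{\nu+3}\vartheta\wedge a,\qquad a\in\Gamma(\Lambda^-\otimes\mathbb C).$$
The correspondence $h\leftrightarrow a$ is independent of $\nu$, and the Reeb weight of $a$ exceeds that of $h$ by 3. Since $d\vartheta\wedge a=0$,
$$d\beta=r^{\nu+3}\Big(i(\nu+3)\frac{dr}{r}\wedge\eta\wedge a-\vartheta\wedge da\Big).\tag{1}$$

Suppose $h$ is TT with $Ph=\mu h$, and take $\nu$ as in Proposition 2.3. Then $\beta$ is harmonic, so $d^*\beta$ is a harmonic coclosed 2-form. By (C4), $\iota_Vd^*\beta$ is a harmonic 1-form of rate $\nu$. It annihilates $V$, and $\nu(\nu+4)=\mu\le0$, so it vanishes by (C1).

Now $d^*\beta$ is a non-zero multiple of $*d\beta$. Hence $dr\wedge d\beta=0$, and (1) gives $\eta\wedge da=0$. So $a\in A_q$ for some $q$.

Conversely, let $a\in A_q$ and take $\nu=q-3$ in (1). Then $\beta$ is closed, and hence also coclosed. So $\Psi^{-1}\beta$ is harmonic and TT. By (C3), $h$ is TT and
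$$Ph=(q-3)(q+1)h=\big((q-1)^2-4\big)h .$$
This gives the summands with $\epsilon=-1$.

*Type $(2,0)$.* Conjugation gives the summands with $\epsilon=1$. ∎

Adding the vertex to $C$ gives a normal affine variety with a rational, hence Cohen–Macaulay, singularity [vC2]. Consequently $H^1(C,\mathcal O)=0$, and $H^1(C,\Theta)$ is the finite-dimensional space of first-order deformations [Schl].

**Proposition 3.2.** *$A_q$ is isomorphic to the subspace of $T^1$ of weight $q-3$.*

*Proof.* Contraction with $\Omega$ identifies that subspace with the weight-$q$ part of the Dolbeault group $H^{2,1}(C)$. We show that
$$a\mapsto[r^q\vartheta\wedge a]$$
is a bijection onto this part.

*Injectivity.* Suppose $r^q\vartheta\wedge a=\bar\partial\gamma$. The $(1,1)$-form $r^{-q}\bar a$ is $\bar\partial$-closed, since its differential is $-qr^{-q}\vartheta\wedge\bar a$. The form $\gamma\wedge r^{-q}\bar a$ has type $(3,1)$, so
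$$d(\gamma\wedge r^{-q}\bar a)=\vartheta\wedge a\wedge\bar a .$$
Integrating over $\{r=1\}$ gives $\int_M|a|^2=0$.

*Surjectivity.* The closure of the Reeb flow is a compact torus. By averaging over it, represent a given class by a form $\varphi$ with $\mathcal L_\xi\varphi=iq\varphi$. Solve the radial equation
$$(\mathcal L_V-q)\gamma=2\iota_{\bar Z}\varphi$$
for a $(2,0)$-form $\gamma$ that vanishes along $r=1$. By uniqueness $\mathcal L_\xi\gamma=iq\gamma$, so $\iota_{\bar Z}\bar\partial\gamma=\iota_{\bar Z}\varphi$.

After subtracting $\bar\partial\gamma$, we have $\iota_{\bar Z}\varphi=0$ and hence $\mathcal L_{\bar Z}\varphi=0$. Therefore
$$\varphi=r^q(\vartheta\wedge a+b),$$
where $a$ and $b$ are horizontal forms on $M$ of weight $q$, of types $(1,1)$ and $(2,1)$.

Write $d_H=\partial_H+\bar\partial_H$ for the horizontal part of $d$. For horizontal $c$ of weight $q$, we have $\bar\partial(r^qc)=r^q\bar\partial_Hc$. So $\bar\partial\varphi=0$ reads
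$$\bar\partial_Ha=0,\qquad \bar\partial_Hb=-2i\,\omega_0\wedge a.\tag{2}$$

The Hodge decomposition holds for $\bar\partial_H$ in each fixed weight. Indeed, if $\Box_H$ is its Laplacian, then $2\Box_H-\mathcal L_\xi^2$ is elliptic, self-adjoint and commutes with $\mathcal L_\xi$. After adding a form $\bar\partial(r^q\vartheta\wedge c)$ to $\varphi$, we may therefore assume $\bar\partial_H^*a=0$.

Write $a=a_-+f\omega_0$ with $a_-$ primitive. The horizontal Hodge star sends $a$ to $-a_-+f\omega_0$. So the two equations for $a$ become
$$\bar\partial_Ha_-=-\bar\partial_Hf\wedge\omega_0,\qquad \partial_Ha_-=\partial_Hf\wedge\omega_0 .$$
Since $d_H^2a_-=-2iq\,\omega_0\wedge a_-=0$, it follows that
$$(\bar\partial_H\partial_Hf-\partial_H\bar\partial_Hf)\wedge\omega_0=0.$$
This says $d_H^*d_Hf=0$, so $d_Hf=0$. As $\ker\eta$ is bracket-generating, $f$ is constant. Wedging the second equation in (2) with $\eta$ and integrating gives $f=0$. Hence $a\in A_q$ and $\bar\partial_Hb=0$.

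Finally, write $r^qb=r^3\sigma\wedge\psi$, with $\psi$ a $(0,1)$-form. The form $r^3\sigma$ is holomorphic and nowhere zero, so $\bar\partial\psi=0$. Since $H^1(C,\mathcal O)=0$, the form $r^qb$ is $\bar\partial$-exact. ∎

**Proof of Theorem B.** Combine Propositions 3.1 and 3.2, with $q=w+3$. The symmetry comes from $A_{-q}=\overline{A_q}$. Harmonic 2-forms on $M$ are basic, primitive and of type $(1,1)$ [BG, SWW], so $\dim A_0=b_2(M)$. ∎

## 4. The five-sphere

Let $f=\sum z_j^{a_j}$ and $\varepsilon=\sum1/a_j-1$. We use three known facts, all stated in [LST].

- If $0<\varepsilon<3/\max a_j$, then $L(a)$ has a Sasaki–Einstein metric whose Reeb field generates the standard weighted circle action.
- Its volume is $\frac1{27}\varepsilon^3a_0a_1a_2a_3$ times that of the unit sphere.
- (Brieskorn.) If two of the exponents are each coprime to all the others, then $L(a)$ is a homotopy sphere. It is then diffeomorphic to $S^5$.

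On $C=\{f=0\}\setminus\{0\}$ there is an exact sequence
$$0\to\Theta\to\mathcal O^4\xrightarrow{df}\mathcal O\to0 .$$
Since $H^1(C,\mathcal O)=0$, it identifies $T^1$ with the Jacobian ring of $f$, with weights lowered by the weight of $f$.

The form $\Omega$ has weight 3. It is a constant multiple of the residue of $dz_0\cdots dz_3/f$, because a nowhere vanishing homogeneous holomorphic function on $C$ is constant. Hence $f$ has weight $3/\varepsilon$, and the weights of $T^1$ are
$$w=\frac3\varepsilon\Big(\sum_j\frac{k_j}{a_j}-1\Big),\qquad 0\le k_j\le a_j-2.\tag{3}$$

### Proof of Theorem A

The three facts apply to the following links.

| $a$ | $1/\varepsilon$ | $27\,\mathrm{Vol}/\mathrm{Vol}(S^5)$ |
|---|---|---|
| $(2,3,7,40)$ | $840$ | $2/840^2$ |
| $(2,3,7,41)$ | $1722$ | $1/1722^2$ |
| $(2,3,11,13)$ | $858$ | $1/858^2$ |
| $(2,3,7,35)$ | $210$ | $7/210^2$ |

The volumes show that the metrics are non-round and pairwise non-isometric. By the theorems of Gallot and Berger, their cones have holonomy $SU(3)$.

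**Linear stability.** In each case $1/\varepsilon=\operatorname{lcm}(a_j)$, so all weights in (3) lie in $3\mathbb Z$. The weight $-3$ is absent because $b_2(S^5)=0$. By Theorem B, all four metrics are stable.

A weight is zero when $\sum k_j/a_j=1$. Here $k_0=0$, and $k_j=0$ whenever $a_j$ is coprime to the other exponents. In the first three cases there is no solution. By symmetry the weight $-6$ is also absent, so these three metrics are strictly stable.

In the fourth case the solutions correspond to the five monomials
$$z_2^kz_3^{35-5k},\qquad 1\le k\le5 .$$
The weights $0$ and $-6$ each have multiplicity five, so $\dim\ker P=10$. By Proposition 3.1, the Reeb flow acts trivially on $\ker P$.

**Functions.** Each coordinate $z_j$ has weight $3/(\varepsilon a_j)\in3\mathbb Z$. Lemma 2.2 gives $\lambda_1\ge12>8=2\Lambda$. So (K) applies to the first three metrics.

**Isometries.** A Killing field of $M$ preserves $J$, since the holonomy is $SU(3)$. It therefore defines a holomorphic vector field of weight zero on the cone. This extends to a weight-zero polynomial field $Y$ on $\mathbb C^4$ with $Yf\in\mathbb Cf$. After subtracting a multiple of the Euler field, we have $Yf=0$.

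The partial derivatives $f_j$ form a regular sequence. So $Y$ is a polynomial combination of the fields $f_j\partial_k-f_k\partial_j$. These have positive weight, because $1/a_j+1/a_k<1$. Hence $Y=0$, and every Killing field is a multiple of $\xi$.

**The family.** Let $a=(2,3,7,35)$, with metric $g_0$. For small $t\in\mathbb C^5$ put
$$f_t=f+\sum_{k=1}^5t_kz_2^kz_3^{35-5k}.$$
The links form a smooth family of Sasakian structures with a fixed circle action.

At $g_0$, the transverse Kähler–Einstein Monge–Ampère equation linearizes to a multiple of $\Delta_M-12$ on basic functions. By Matsushima's theorem, a non-zero element of its kernel would give a Killing field not proportional to $\xi$. So the linearization is invertible. The implicit function theorem gives a smooth family of Sasaki–Einstein metrics $g_t$, with cones $\{f_t=0\}$.

Each derivative $\dot g$ at $t=0$ is the sum of a Lie derivative and an element of $\ker P$ [Be, Chapter 12]. We claim that the resulting real-linear map $\mathbb C^5\to\ker P$ is injective.

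Suppose $\dot g$ is a Lie derivative. After pulling back by diffeomorphisms, we may assume $\dot g=0$. Then $\dot J$ is parallel on $C$ and anticommutes with $J$. Holonomy $SU(3)$ forces $\dot J=0$. Hence the Kodaira–Spencer class in $H^1(C,\Theta)$ vanishes. Up to sign, this is the class of $\dot f$ in the Jacobian ring, so $\dot t=0$. This proves the claim.

Both spaces have real dimension ten, so the map is an isomorphism. Thus every element of $\ker P$ is integrable. By (K), $g_0$ is a local maximum of the entropy. The entropy is constant along the family of critical points $g_t$, so $g_t$ is also a local maximum for small $t$. The second part of (K) applies to all these metrics.

By Koiso's theorem [Be, 12.49], the Einstein metrics near $g_0$ in an Ebin slice lie in a manifold with tangent space $\ker P$. Our family fills this manifold near $g_0$. The identity component of $\mathrm{Isom}(g_0)$ acts trivially on its tangent space, and hence on it. So the moduli space is locally the quotient of a ten-dimensional manifold by a finite group. ∎

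### Proof of Corollary C

If $b_2(M)=0$, the Reeb field generates a circle action, by Süß [Sü]. Its stabilizers are finite and have bounded order, so $\mathbb Z_\ell$ acts freely for large primes $\ell$.

By Proposition 3.1, a circle-invariant eigentensor with $\mu<0$ comes from $A_0$, which is zero. So the negative eigenspaces involve only finitely many characters of the circle, all non-trivial. For large $\ell$, none of them is trivial on $\mathbb Z_\ell$. Hence $M/\mathbb Z_\ell$ is stable.

If $0$ is not a weight of $T^1$, the same argument covers $\mu=0$ and gives strict stability. Lemma 2.2 and (K) then give dynamical stability for large $\ell$.

By (3), this applies to $L(2,2,s,s+2)\cong S^5$ for every odd $s\ge3$. These links satisfy the existence criterion, and their volumes tend to zero. ∎

## 5. The 3-Sasakian case

We prove Theorem D(1). Now $m=2n+2\ge4$. The cone has parallel complex structures $J_1,J_2,J_3$, and the fields $\xi_j=J_jV$ generate an action of $Sp(1)$. In this section, *horizontal* means annihilated by all three $\xi_j$.

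Let $h,\mu,\nu,H$ be as in Proposition 2.3. Applying that proposition to each $J_j$ shows that $h$ is horizontal. Decompose $H$ under conjugation by the $J_j$:
$$H=H_0+J_1\alpha_1+J_2\alpha_2+J_3\alpha_3 .$$
Here $H_0$ is symmetric, the $\alpha_j$ are skew, and all four commute with every $J_j$. All four are harmonic, divergence-free, and annihilated by $V$ and the $\xi_j$.

The 2-form $J_2H_0$ has type $(2,0)+(0,2)$ for $J_1$. So $\nabla^*\nabla(J_2H_0)=0$, and (C1) gives $H_0=0$.

Let $E_\mu$ be the space of horizontal coclosed 2-forms $a$ on $M$ that have type $(1,1)$ for every $J_j$ and satisfy
$$\Delta_Ma=(\mu+8n)a .$$
By (C2) and (C3), the formulas $\alpha_j=r^{\nu+2}a_j$ give an isomorphism
$$\ker(P-\mu)\cong E_\mu\oplus E_\mu\oplus E_\mu\qquad(\mu\le0).\tag{4}$$
In particular $\mu\ge-8n$, so $\nu$ is real and lies in $[-2,0]$.

**Lemma 5.1.** *Let $0\ne a\in E_\mu$ satisfy $\mathcal L_{\xi_1}a=ika$ with $k\ge0$. Then $\nu=k-2$ or $\nu\ge k$.*

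*Proof.* Use the complex structure $J_1$. The harmonic $(1,1)$-form $\alpha=r^{\nu+2}a$ satisfies $\bar\partial^*\alpha=0$ and $\iota_{\bar Z}\alpha=0$. Lemma 2.1 gives $\nu\ge k-2$, with equality exactly when $\bar\partial\alpha=0$.

Suppose $\nu>k-2$. Then $\beta=\bar\partial\alpha$ is a non-zero harmonic $(1,2)$-form. It has rate $\nu-1>-3\ge1-m$, and $\nabla_{\xi_1}\beta=i(k+1)\beta$.

Since $J_2$ is parallel, the form $\beta(J_2\cdot,J_2\cdot,J_2\cdot)$ is harmonic, with the same rate and the same eigenvalue of $\nabla_{\xi_1}$. Its type is $(2,1)$. Lemma 2.1 now gives $\nu-1\ge(k+1)-2$. ∎

The weights $k$ are integers, and after conjugation we may assume they are non-negative. There are therefore three cases.

- **$\nu=-2$, $\mu=-8n$.** Here $k=0$ and $E_\mu$ consists of harmonic forms. Every harmonic 2-form is horizontal and of type $(1,1)$ for each Sasakian structure [BG]. So $\dim E_\mu=b_2(M)$.
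- **$\nu=-1$, $\mu=-(4n+1)$.** Here all weights are $\pm1$, so $-1\in Sp(1)$ acts by $-1$ on $E_\mu$. If the generic orbit is $SO(3)$, this element acts trivially on $M$, and $E_\mu=0$.
- **$\nu=\mu=0$.** Here all weights lie in $\{0,\pm2\}$. So $E_0$ contains only trivial and adjoint representations of $Sp(1)$.

Together with (4), this proves Theorem D(1). ∎

## 6. An infinite family in dimension seven

For each $k\ge2$, Hitchin constructed a positive Einstein orbifold $O_k$ which, suitably oriented, has $W^+=0$ [Hi]. Its underlying space is $S^4$, and it has cone angle $2\pi/k$ along a Veronese surface $\Sigma\cong\mathbb{RP}^2$.

Let $H_k$ be the $SO(3)$ frame bundle of $\Lambda^+O_k$. Grove, Wilking and Ziller proved that $H_k$ is a smooth 3-Sasakian manifold [GWZ, Theorems B and C]. They also showed that the universal cover of $H_{2j-1}$ is 2-connected with $\pi_3=\mathbb Z_j$, and that the universal cover of $H_{2j}$ has $b_2=1$. In particular, $O_k$ does not have constant curvature, since otherwise $H_k$ would be covered by $S^7$.

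By Lemma 2.2 and (K), Theorem D(2) follows once we show that $E_\mu=0$ for all $\mu\le0$.

**Reduction to the base.** An element $a\in E_\mu$ is horizontal and anti-self-dual. Thus $*a=\pm\eta_1\wedge\eta_2\wedge\eta_3\wedge a$. The horizontal parts of the $d\eta_j$ are self-dual, so $d^*a=0$ says that the horizontal part of $da$ vanishes.

By Section 5, only trivial and adjoint representations occur in $E_\mu$. A trivial summand gives a closed anti-self-dual form on $O_k$, which vanishes because $b_2(O_k)=0$. An adjoint summand gives a $\Lambda^+$-valued anti-self-dual form killed by $d^\nabla$. This is a harmonic element of degree two in the elliptic complex
$$0\to\Omega^0(\Lambda^+)\xrightarrow{d^\nabla}\Omega^1(\Lambda^+)\xrightarrow{d^-}\Omega^-(\Lambda^+)\to0 .$$
Write $h^0,h^1,h^2$ for the dimensions of its cohomology groups. We must show $h^2=0$.

**Vanishing of $h^0$ and $h^1$.** Scale $O_k$ so that $\mathrm{Ric}=3g$. In a local quaternionic frame $J_1,J_2,J_3$, the curvature of $\Lambda^+$ is
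$$F(X,Y)=-\tfrac12\sum_j\langle J_jX,Y\rangle\,[J_j,\cdot\,].$$
Its values span $\mathfrak{so}(3)$, so $h^0=0$.

For $b\in\Omega^1(\Lambda^+)$, the instanton Weitzenböck formula reads
$$\|(d^\nabla)^*b\|^2+2\|d^-b\|^2=\|\nabla b\|^2+3\|b\|^2+2\langle\mathcal Fb,b\rangle,$$
where $(\mathcal Fb)(X)=\sum_jF(e_j,X)b(e_j)$.

The bundle $T^*\otimes\Lambda^+$ has irreducible parallel summands of ranks 4 and 8. The first consists of the elements $\sum_j(J_jY)^\flat\otimes J_j$, and substitution gives $\mathcal F=-2$ on it. Since $\mathcal F$ is trace-free, it equals $1$ on the second. So the right side is
$$\|\nabla b_4\|^2-\|b_4\|^2+\|\nabla b_8\|^2+5\|b_8\|^2 .$$

On 1-forms, $\nabla^*\nabla=\Delta-3$. We have $\Delta\ge6$ on coclosed forms and, by Lichnerowicz, $\Delta\ge4$ on exact forms. Equality in the second bound would give a non-constant function $\phi$ with $\nabla^2\phi=-\phi g$. Then $W(\cdot,\cdot)\nabla\phi=0$. In dimension four, this forces $W=0$ on the dense set where $\nabla\phi\ne0$. That is impossible, since $O_k$ does not have constant curvature.

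Hence $\nabla^*\nabla>1$ on 1-forms, and $h^1=0$.

**The index.** We apply Kawasaki's orbifold index theorem [Ka]. The integral over $O_k$ contributes
$$\tfrac32(\chi_{\rm orb}-\tau_{\rm orb})-2p_1(\Lambda^+)=-\tfrac52\chi_{\rm orb}-\tfrac{15}2\tau_{\rm orb},$$
using $p_1(\Lambda^+)=2\chi_{\rm orb}+3\tau_{\rm orb}$. By Atiyah and LeBrun [AL], these curvature integrals are
$$\chi_{\rm orb}=2-(1-k^{-1})\chi(\Sigma),\qquad \tau_{\rm orb}=-\tfrac13(1-k^{-2})[\Sigma]^2 .$$

Let $u$ and $v$ be the Euler densities of the tangent and orbifold normal bundles of $\Sigma$. Then $\int u=\chi(\Sigma)$ and $\int v=[\Sigma]^2/k$.

For a $k$-th root of unity $\zeta\ne1$, put $x=e^u$ and $y=\zeta e^v$. The equivariant Chern characters of $T$, $\Lambda^-$ and $\Lambda^+$ are
$$x+x^{-1}+y+y^{-1},\qquad 1+x/y+y/x,\qquad 1+xy+(xy)^{-1}.$$
The fixed-point density of $\zeta$ is the degree-two part of
$$\frac{u\,\operatorname{ch}\big((1-T+\Lambda^-)\otimes\Lambda^+\big)}{(1-x)(1-x^{-1})(1-y)(1-y^{-1})}=-\frac{u\,(x+y)\big(1+xy+(xy)^{-1}\big)}{(1-x)(1-y)} .$$
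This part equals
$$-\tfrac12(\zeta+3+\zeta^{-1})\,u+\Big(\frac{6\zeta}{(1-\zeta)^2}-\zeta-\zeta^{-1}\Big)v .$$

Now sum over $\zeta\ne1$, using $\sum\zeta=-1$ and $\sum\zeta/(1-\zeta)^2=-(k^2-1)/12$. Integrating and dividing by $k$ gives the singular contribution
$$\frac{5-3k}{2k}\,\chi(\Sigma)+\frac{5-k^2}{2k^2}\,[\Sigma]^2 .$$
Adding the two contributions, we find
$$h^2=h^0-h^1+h^2=-5+\chi(\Sigma)+2[\Sigma]^2 .$$

The Veronese surface has $\chi(\Sigma)=1$ and $[\Sigma]^2=\pm2$. So the right side is $0$ or $-8$. Since $h^2\ge0$, we conclude that $h^2=0$. This proves Theorem D(2). ∎
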